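\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\K}{\mathsf K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\pw}{\mu^{O(1)}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Large solutions of 3D inviscid compressible MHD]{Magnetic Stabilization of Large Compressible Flows: Global Regularity for the 3D Inviscid MHD Equations in a Strong Field}
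\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 3D inviscid resistive compressible magnetohydrodynamic (MHD) equations on $\T^3$ are known to have global smooth solutions for small perturbations of a Diophantine magnetic field. We prove global regularity for large perturbations. Let the background field be $\La n$ and let the sound speed be of order $\La$. For almost every $n\in\R^3$ and all large $\La$, every smooth perturbation of Sobolev norm at most $\La^\alpha$ generates a global smooth solution that converges to the equilibrium. Here $\alpha>0$ is an absolute constant, and the data need no symmetry or preparation. The result holds for the heat-conducting gas and for the isentropic gas, where resistivity is the only dissipation. It includes isentropic data that form shocks when the field is removed.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

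This paper shows that a strong magnetic field can keep a large inviscid compressible flow smooth for all time. On $\T^3=(\R/2\pi\Z)^3$, with normalized measure, we consider
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla P=(\curl h)\times h,\\
&c_v\rho(\partial_t\vartheta+u\cdot\nabla\vartheta)-\kappa\Delta\vartheta+P\dv u=\sigma|\curl h|^2,\\
&\partial_th-\sigma\Delta h+u\cdot\nabla h-h\cdot\nabla u+h\dv u=0,\qquad \dv h=0 .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$, the temperature $\vartheta$ and the magnetic field $h$. We treat two cases together, with a large parameter $\La$.
\begin{itemize}
\item In the \emph{conductive case}, $P=R\rho\vartheta$, and the equilibrium is $(\rho,u,\vartheta,h)=(1,0,\La^2/R,\La n)$.
\item In the \emph{isentropic case}, the third equation is deleted, $P=\La^2\rho^\gamma/\gamma$ with $\gamma>1$, and the equilibrium is $(\rho,u,h)=(1,0,\La n)$.
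\end{itemize}
The positive constants $R,c_v,\kappa,\sigma$ and the vector $n\in\R^3$ are fixed. Thus a flow of unit speed has Mach and Alfv\'en numbers of order $1/\La$.

Wang and Xin \cite{WX} proved the global stability of a uniform field for the conductive system in a strip. Wu, Xu and Zhai \cite{WXZ} proved it on $\T^3$ under the Diophantine condition
\begin{equation}\label{dio}
|n\cdot k|\ge c|k|^{-r}\qquad\text{for all }k\in\Z^3\setminus\{0\},
\end{equation}
which had been used for incompressible MHD by Chen, Zhang and Zhou \cite{CZZ}. Li and Qiao \cite{LQ} then settled the isentropic case, which was left open in \cite{WXZ}. Other combinations of dissipation are studied in \cite{QSWX,QWXZ}. All these theorems concern perturbations so small that the linear damping controls the nonlinearity from the start. The experiments that motivate \cite{WXZ} concern the suppression of turbulence, where the nonlinearity is initially dominant.

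That a strong field should stabilize large perturbations goes back to Kraichnan \cite{Kr}. For incompressible fluids this was proved by Bardos, Sulem and Sulem \cite{BSS} in the ideal case, and in \cite{CCJL,JJ,JRZ} in the presence of viscosity. Jiang, Ren and Zhou \cite{JRZ} formulate the expected statement as global existence for data bounded by a positive power of the field strength. They single out the inviscid resistive case as the one that remains. A gas presents a further obstacle, since its compressive waves steepen however fast they travel. We know of no earlier result of this kind for inviscid compressible MHD.

To state ours, set $\lambda=\sqrt{R/c_v}$ in the conductive case and $\lambda=0$ in the isentropic case. Define the perturbation $U=(a,u,\theta,b)$ by
\begin{equation}\label{var}
\rho=e^{a/\La},\qquad \vartheta=\frac{\La^2}{R}\Big(1+\frac{\lambda\theta}{\La}\Big),\qquad h=\La n+b .
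\end{equation}
In the isentropic case $\theta$ is omitted. In these variables the energy is comparable to $\|U\|_{L^2}^2$, uniformly in $\La$. As in \cite{WXZ}, we assume
\begin{equation}\label{norm}
\int\rho=1,\quad \int\rho u=\int b=0,\quad
\int\Big(c_v\rho\vartheta+\frac{\rho|u|^2+|b|^2}{2}\Big)=\frac{c_v\La^2}{R},
\end{equation}
the last condition only in the conductive case. These conditions are preserved in time. They choose the frame and identify the limiting equilibrium.

\begin{theorem}\label{main}
There are absolute constants $N\in\mathbb N$ and $\alpha,\beta>0$ for which the following holds, in both the conductive and the isentropic case, for almost every $n\in\R^3$. There exist $\La_0$ and $C$, depending only on $n$ and the physical constants, such that if $\La\ge\La_0$ and the smooth initial data satisfy $\dv b_0=0$, \eqref{norm} and
\[
\|U_0\|_{H^N}\le M,\qquad 1\le M\le\La^{\alpha},
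\]
then \eqref{mhd} has a unique global smooth solution. Moreover, for all $t\ge0$,
\[
\|U(t)\|_{H^N}\le CM^\beta,\qquad \|U(t)\|_{H^4}\le CM^\beta(1+t)^{-2}.
\]
\end{theorem}

In particular, take any smooth $u_0$ and any smooth solenoidal $b_0$, both of mean zero and of arbitrary size. Together with $\rho_0=1$ and the constant temperature prescribed by \eqref{norm}, they generate a global smooth flow once $\La$ is large.

The theorem can also be read at the fixed equilibrium of \cite{WXZ}. Put $\nu=1/\La$ and pass to the functions $(\rho,\nu u,\nu^2\vartheta,\nu h)(\nu t,x)$.

\begin{corollary}\label{cor}
Consider \eqref{mhd} with diffusivities $\nu\sigma,\nu\kappa$ and with the equilibrium and normalization corresponding to $\La=1$. For almost every $n$ and all small $\nu>0$, smooth data with $\|U_0\|_{H^N}\le\nu^{1-\alpha}$ generate global smooth solutions that converge to the equilibrium.
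\end{corollary}

Dissipation and nonlinearity balance at amplitude $\nu$. The corollary passes this level by a power of $\nu$.

\begin{remark}
In the isentropic case it is the field that prevents shocks. Take $\rho_0=1$, $u_0=(\sin x_1,0,0)$ and $b_0=0$. If $n=0$, or if $n$ is parallel to $(1,0,0)$, then $h$ stays constant and $(\rho,u)$ solves the 1D Euler equations. By the theorem of Lax \cite{Lax}, it breaks down in finite time for every large $\La$. By Theorem \ref{main}, the same data give a global smooth solution for almost every $n$ and all large $\La$. This example also shows that some condition on $n$ is necessary.
\end{remark}

\begin{remark}
The admissible vectors $n$ are described in Section \ref{sec:wave}. Besides \eqref{dio}, they satisfy a Diophantine condition on three-wave interactions. Our $N$ is large and our $\alpha$ is small, and we do not determine their optimal values. We also do not treat the whole space, or a strong field at fixed sound speed.
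\end{remark}

The proof has to overcome two difficulties.

The first is to control the low-order norms while the nonlinearity is large. The linearized system carries Alfv\'en, fast, slow and, in the conductive case, entropy waves, and all but the last oscillate at a rate of order $\La$. Averaged over these oscillations, the diffusion of $(\theta,b)$ acts on every wave. For almost every $n$, we show that three non-collinear wave vectors resonate only when the interaction coefficient vanishes. Up to small errors, the solution therefore splits into planar pieces, one for each line of $\Z^3$, and each piece obeys the energy inequalities of a viscous Burgers equation. This gives
\begin{equation}\label{introlow}
\|U(t)\|_{H^s}\le CM^{2s+3}(1+t)^{-2}
\end{equation}
for a fixed $s<N$, as long as the $H^N$ norm is at most a small power of $\La$.

The second difficulty is that averaging fails at high frequencies, where the absence of viscosity is felt. Vortical modes with wave vector nearly orthogonal to $n$ are almost undamped. In the isentropic case, so are sound waves with wave vector nearly parallel to $n$. The usual energy estimate bounds their growth by an exponential of a power of $M$, which would restrict $M$ to a power of $\log\La$. We use instead the fact that the large-scale flow is never resonant with these modes. It oscillates rapidly when seen by a vortex at rest, and also when seen by a sound wave running along the field. We add corrections to the top-order energy that exploit this without losing derivatives, and obtain
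\begin{equation}\label{introhigh}
\|U(t)\|_{H^N}\le CM^\beta .
\end{equation}
The bounds \eqref{introlow} and \eqref{introhigh} close a bootstrap argument up to a time when the solution is small.

Several ingredients come from earlier work. Averaging over fast waves on the torus is due to Schochet \cite{Sch}, and Babin, Mahalov and Nicolaenko \cite{BMN} used it to obtain large solutions for rotating viscous fluids. Burgers equations for resonant planar waves appear in Majda and Rosales \cite{MR}, and in the work of Masmoudi \cite{Mas} and Danchin \cite{Dan} on the low Mach number limit of viscous flows. Jiang and Levermore \cite{JL} showed that averaging turns partial diffusion into full diffusion under the Kawashima condition, which fails for \eqref{mhd}. Our compensating functionals follow Shizuta and Kawashima \cite{SK}, and the hidden damping they detect is that of \cite{WXZ,LQ}. Correcting the energy rather than the unknown is in the spirit of \cite{HITW}.

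The rest of the paper is organized as follows. Section \ref{sec:wave} describes the waves and selects $n$. Section \ref{sec:small} proves a small-data theorem that is uniform in $\La$. Sections \ref{sec:low} and \ref{sec:high} establish \eqref{introlow} and \eqref{introhigh}. Section \ref{sec:proof} completes the proof.

\section{The wave structure}\label{sec:wave}

This section reformulates the system and bounds all the small divisors that we need. The constants $C,c>0$ may depend on $n$ and the physical constants, but never on $\La\ge1$, $M$ or a frequency. We write $\|\cdot\|$ for the $L^2$ norm, $\langle f,g\rangle=\int f\cdot\bar g$, $\hat k=k/|k|$ and $\hat n=n/|n|$. We fix
\begin{equation}\label{exps}
\tau=512,\qquad s=8\tau+10,\qquad N=2s+3\tau+2 .
\end{equation}
Note that $N$ is even.

Let $\Theta=1+\lambda\theta/\La$ in the conductive case and $\Theta=\rho^{\gamma-1}$ in the isentropic case. Write $D_t=\partial_t+u\cdot\nabla$ and rename $\kappa/c_v$ as $\kappa$. Then \eqref{mhd} becomes
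\begin{equation}\label{sys}
\left\{\begin{aligned}
&D_ta+\La\dv u=0,\\
&D_tu+\La\Theta\nabla a+\lambda\La\nabla\theta-\rho^{-1}(\curl b)\times h=0,\\
&D_t\theta+\lambda\La\Theta\dv u=\kappa\rho^{-1}\Delta\theta+\lambda\sigma(\La\rho)^{-1}|\curl b|^2,\\
&D_tb-h\cdot\nabla u+h\dv u=\sigma\Delta b,\qquad\dv b=0 .
\end{aligned}\right.
\end{equation}
In the isentropic case all $\theta$ components are deleted, here and below. The left side has the form $\partial_tU+\sum_jA_j\partial_jU$, where $A_j=\La B_j(U/\La)$ and the smooth matrices $B_j$ do not depend on $\La$. The matrices $GA_j$ are symmetric for
\[
G=\operatorname{diag}(\rho\Theta,\ \rho I,\ \rho/\Theta,\ I).
\]
We always work in a range $\|U\|_{L^\infty}\le c_*\La$ in which $\frac12\le\rho,\Theta\le2$. There, Moser's inequality gives $\|A_j-\La B_j(0)\|_{H^\ell}\le C_\ell\|U\|_{H^\ell}$.

The local theory of symmetric hyperbolic--parabolic systems \cite{Kaw} gives a unique smooth solution. It continues as long as $\rho$ and $\Theta$ stay in a compact subset of $(0,\infty)$ and $\|U\|_{H^N}$ stays bounded.

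Separating the linear terms, we write
\begin{equation}\label{lin}
\partial_tU+\La\cL U-\K\Delta U=F,\qquad F=Q(U,U)+F_1,\qquad \K=\operatorname{diag}(0,0,\kappa,\sigma I).
\end{equation}
The symbol of $\cL$ is $iH(k)$, where $H(k)$ is the real symmetric matrix
\[
H(k)U=\big(k\cdot u,\ \ k(a+\lambda\theta+n\cdot b)-(n\cdot k)b,\ \ \lambda k\cdot u,\ \ n(k\cdot u)-(n\cdot k)u\big).
\]
The symmetric bilinear form $Q$ is given by
\begin{align*}
Q(U,U)=\big(&-u\cdot\nabla a,\ \ -u\cdot\nabla u-\Theta_1\nabla a+(\curl b)\times(b-an),\\
&-u\cdot\nabla\theta-\lambda^2\theta\dv u,\ \ -u\cdot\nabla b+b\cdot\nabla u-b\dv u\big),
\end{align*}
with $\Theta_1=\lambda\theta$ or $\Theta_1=(\gamma-1)a$ in the two cases. Put $Y=\|U\|_{H^4}$. Product and composition estimates give, for $\ell\ge4$,
\begin{equation}\label{Fest}
\|F\|_{H^{\ell-2}}\le C_\ell(Y+Y^2)\|U\|_{H^\ell},\qquad
\|F_1\|_{H^{\ell-2}}\le C_\ell\La^{-1}(1+\|U\|_{H^\ell})^3 .
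\end{equation}
By \eqref{norm}, we have $\int b=0$ and
\[
\int a=-\La\int\Big(\rho-1-\frac a\La\Big),\quad \int u=\int(1-\rho)u,\quad
\int\theta=\int(1-\rho)\theta-\frac{\lambda}{2\La}\int(\rho|u|^2+|b|^2).
\]
Hence
\begin{equation}\label{mean}
|\widehat U(0)|\le C\La^{-1}\|U\|^2 .
\end{equation}

For $k\neq0$ we restrict $H(k)$ and $\K$ to their common invariant subspace $\{k\cdot b=0\}$. Let $c_s=\sqrt{1+\lambda^2}$. The eigenvalues of $H(k)$ are the following.
\begin{itemize}
\item The entropy eigenvalue $0$, in the conductive case only. Its eigenvector has $u=b=0$ and $a=-\lambda\theta$.
\item The Alfv\'en eigenvalues $\pm n\cdot k$. Their eigenvectors have $a=\theta=0$, $u\parallel n\times k$ and $b=\mp u$.
\item The four roots of
\begin{equation}\label{quartic}
\chi_k(\omega)=\omega^4-(c_s^2+|n|^2)|k|^2\omega^2+c_s^2(n\cdot k)^2|k|^2 .
\end{equation}
\end{itemize}
The roots of $\chi_k$, with independent signs, are
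\begin{equation}\label{roots}
\omega=\tfrac12|k|\big(\pm|n+c_s\hat k|\pm|n-c_s\hat k|\big).
\end{equation}

\begin{lemma}\label{two}
Assume \eqref{dio} with $r=3$, and $|n|\ne1$. Let $k\in\Z^3\setminus\{0\}$.
\begin{enumerate}
\item The eigenvalues of $H(k)$ are simple. Any two differ by at least $c|k|^{-\tau}$, and the nonzero ones satisfy $|\omega|\ge c|k|^{-\tau}$. In the isentropic case they also satisfy $|\omega\pm\hat n\cdot k|\ge c|k|^{-\tau}$.
\item Every unit eigenvector $e$ satisfies $\K e\cdot e\ge c|n\times\hat k|^2\ge c|k|^{-\tau}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As observed in \cite{LQ}, some component of $n\times k$ equals $n\cdot k'$ with $k'\in\Z^3$ and $0<|k'|\le|k|$. So $|n\times k|\ge c|k|^{-3}$.

Put $X_\pm=|k||n\pm c_s\hat k|$. The roots \eqref{roots} differ by $X_+$, $X_-$ or $X_+\pm X_-$. We have $X_\pm\ge|n\times k|$ and $|X_+-X_-|\ge c|n\cdot k|$. Next,
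\[
\chi_k(0)=c_s^2(n\cdot k)^2|k|^2,\qquad \chi_k(\pm n\cdot k)=-(n\cdot k)^2|n\times k|^2,
\]
and, when $c_s=1$,
\[
\chi_k(\pm\hat n\cdot k)=-(\hat n\cdot k)^2|\hat n\times k|^2 .
\]
Each of these numbers is at least $c|k|^{-12}$ in modulus and is a product of four differences of size $O(|k|)$. So each difference is at least $c|k|^{-15}$. The remaining differences are nonzero fixed multiples of $n\cdot k$, because $|n|\neq1$. This proves (1).

Part (2) is clear for the entropy eigenvector. Let $\omega\ne0$. Since $H(k)$ exchanges $u$ with $(a,\theta,b)$, we have $|u|^2=|a|^2+|\theta|^2+|b|^2=\frac12$. In the conductive case $\theta=\lambda a$, so $\K e\cdot e\ge c$. In the isentropic case, insert $\omega u=ka+O(|k||b|)$ into the equation for $b$ to get
\[
\omega^2b=a\big(|k|^2n-(n\cdot k)k\big)+O(|k|^2|b|).
\]
Thus $|a||n\times\hat k|\le C|b|$, and (2) follows.
\end{proof}

Let $k_1+k_2+k_3=0$ and let $\omega_i$ be an eigenvalue of $H(k_i)$. We call the triple \emph{exceptional} if $\omega_i=\epsilon\,n\cdot k_i$ for $i=1,2,3$, with the same $\epsilon\in\{0,1,-1\}$.

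\begin{lemma}\label{three}
For almost every $n$ there is $c>0$ such that every non-exceptional triple of lattice vectors with $k_1\times k_2\ne0$ satisfies
\begin{equation}\label{threewave}
|\omega_1+\omega_2+\omega_3|\ge c\big(\max_i|k_i|\big)^{-\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $n$ by $n/c_s$, we may assume $c_s=1$. Fix $k_1,k_2,k_3$ and put $K=\max|k_i|$. For each $i$ choose either a function $\epsilon_i\,n\cdot k_i$ with $\epsilon_i\in\{0,\pm1\}$, or one of the four functions \eqref{roots}. Exclude the exceptional choices, and let $\Phi(n)$ be the sum. The six points $\pm\hat k_i$ are distinct, and $\Phi$ is real-analytic on their complement, which is connected.

We claim that $\Phi\not\equiv0$. If the $i$-th term is of the form \eqref{roots}, it is not differentiable at $n=\hat k_i$, while the other two terms are. If all terms are linear, then $\Phi=n\cdot\sum\epsilon_ik_i$. Since the $k_i$ span a plane, $\sum\epsilon_ik_i=0$ only when the $\epsilon_i$ are equal, which was excluded.

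Now let each term of the form \eqref{roots} run through all four roots, and let $\mathcal P(n)$ be the product of the resulting sums. It has at most $64$ factors, each of size $O(K(1+|n|))$, and none vanishes identically. It is symmetric in the roots of each $\chi_{k_i}$ involved, and these are monic with coefficients in $\Z[n]$. Hence $\mathcal P$ is a nonzero polynomial in $n$ with integer coefficients and degree at most $64$. For a fixed ball $B$, it follows that $\sup_B|\mathcal P|\ge c_B>0$.

The Brudnyi--Ganzburg inequality \cite{BG} states that a real polynomial of degree at most $d$ on $\R^3$ satisfies $\sup_B|\mathcal P|\le(12|B|/|E|)^d\sup_E|\mathcal P|$ for every measurable $E\subset B$ with $|E|>0$. Therefore
\[
\big|\{n\in B:\ |\mathcal P(n)|<K^{-448}\}\big|\le C_BK^{-7}.
\]
This is summable over $(k_1,k_2)\in\Z^6$. By the Borel--Cantelli lemma, and since each $\mathcal P$ vanishes only on a null set, almost every $n$ satisfies $|\mathcal P(n)|\ge cK^{-448}$ for all these polynomials. Dividing by the other factors gives $|\Phi(n)|\ge cK^{-511}$.
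\end{proof}

From now on we fix a vector $n$ that satisfies $|n|\ne1$, \eqref{dio} with $r=3$, and \eqref{threewave}. Almost every $n$ does. Let $e_{k,\omega}$ be real unit eigenvectors of $H(k)$, and set $z_{k,\omega}=\widehat U(k)\cdot e_{k,\omega}$. By \eqref{lin},
\begin{equation}\label{zeq}
z_{k,\omega}'=-i\La\omega z_{k,\omega}+f_{k,\omega},\qquad f_{k,\omega}=\big(\widehat F(k)-|k|^2\K\widehat U(k)\big)\cdot e_{k,\omega}.
\end{equation}

The resonances that Lemma \ref{three} does not exclude will be handled by two cancellations.

\begin{lemma}\label{null}
\begin{enumerate}
\item Let $l+l'=k$, with all three vectors nonzero. Let $e_1,e_2,e$ be eigenvectors of $H(l),H(l'),H(k)$ with eigenvalues $\epsilon n\cdot l$, $\epsilon n\cdot l'$, $\epsilon n\cdot k$, where $\epsilon\in\{0,\pm1\}$. Then $Q(e_1e^{il\cdot x},e_2e^{il'\cdot x})\cdot e=0$.
\item There is a cubic form $\eta_3$ such that $\int Q(U,U)\cdot U=\int\nabla\eta_3(U)\cdot\cL U$ for every smooth real $U$ with $\dv b=0$.
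\end{enumerate}
\end{lemma}

\begin{proof}
If $u=b=0$, then $Q(U,U)$ has only a velocity component, which is orthogonal to entropy eigenvectors. If $a=\theta=0$, $\dv u=0$ and $b=\mp u$, then $Q(U,U)=(0,-\frac12\nabla(u\cdot u),0,0)$, which is orthogonal to Alfv\'en eigenvectors. Polarization gives (1).

For (2), take $\La=1$ and $\kappa=\sigma=0$ in \eqref{sys}. That system conserves $\int\eta(U)$, where $\eta=\frac12(\rho|u|^2+|b|^2)+\eta_0$ and, in the two cases,
\[
\eta_0=\rho\ln\rho-\rho+1+\lambda^{-2}\rho(\Theta-1-\ln\Theta),\qquad
\eta_0=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)} .
\]
Expand $\eta=\frac12|U|^2+\eta_3(U)+O(|U|^4)$. The cubic part of the identity $\int\nabla\eta(U)\cdot(-\cL U+F)=0$ is (2).
\end{proof}

\section{Uniform stability for small data}\label{sec:small}

This section proves a version of the theorems of \cite{WXZ,LQ} whose smallness threshold does not depend on $\La$. It will be applied after the solution has become small.

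\begin{proposition}\label{small}
There is $\varepsilon_0>0$, independent of $\La\ge1$, with the following property. If a smooth solution satisfies \eqref{norm} and $\varepsilon:=\|U(t_0)\|_{H^s}\le\varepsilon_0$, then it is global. For $t\ge t_0$ and $\ell\ge4$,
\[
\|U(t)\|_{H^4}\le C\varepsilon(1+t-t_0)^{-2},\qquad \|U(t)\|_{H^\ell}\le C_\ell\|U(t_0)\|_{H^\ell}.
\]
\end{proposition}

\begin{proof}
Let $E_\ell=\sum_{|\mathbf j|\le\ell}\int G\,\partial^{\mathbf j}U\cdot\partial^{\mathbf j}U$, which is comparable to $\|U\|_{H^\ell}^2$. The constant part of $A_j$ drops out of all commutators. Since $G$ is a function of $(a,\theta)/\La$, \eqref{sys} gives $|\partial_tG|+|\partial_j(GA_j)|\le C(Y+Y^2)$. The error terms from the right side of \eqref{sys} are at most
\[
C(Y+Y^2)E_\ell+CYE_\ell^{1/2}\|\nabla(\theta,b)\|_{H^\ell},
\]
and the last factor is absorbed by the diffusion. Hence
\begin{equation}\label{energy}
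E_\ell'\le C_\ell(Y+Y^2)E_\ell .
\end{equation}

Next consider the linear equation $v'=-i\La H(k)v-|k|^2\K v$. Let $P_\omega$ be the spectral projections of $H(k)$, and define the Hermitian matrices
\[
\K^\sharp=\sum_\omega P_\omega\K P_\omega,\qquad S=\sum_{\omega\ne\omega'}\frac{P_\omega\K P_{\omega'}}{i(\omega-\omega')} .
\]
Then $i[H,S]=\K-\K^\sharp$. By Lemma \ref{two}, $\K^\sharp\ge c|k|^{-\tau}$ and $|S|\le C|k|^\tau$. Put $\delta=\delta_0|k|^{-3\tau-2}$ with $\delta_0$ small. The quantity $J=|v|^2+\delta\La^{-1}Sv\cdot\bar v$ is comparable to $|v|^2$, and
\[
J'\le(\delta-2|k|^2)\K v\cdot\bar v-\delta\K^\sharp v\cdot\bar v+2\delta|k|^2|S||\K v||v|\le-c\delta|k|^{-\tau}|v|^2 .
\]
In the last step we used $|\K v|^2\le C\K v\cdot\bar v$ and Young's inequality. Thus
\[
|v(t)|\le Ce^{-ct|k|^{-4\tau-2}}|v(0)|\le C|k|^{8\tau+4}(1+t)^{-2}|v(0)|.
\]

Take $t_0=0$. Since $s-2=4+(8\tau+4)$, Duhamel's formula and \eqref{mean} give
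\[
Y(t)\le C\varepsilon(1+t)^{-2}+C\int_0^t(1+t-t')^{-2}\|F(t')\|_{H^{s-2}}\,dt'+CY(t)^2 .
\]
Suppose that $Y(t)\le\sqrt\varepsilon(1+t)^{-2}$ on some time interval. Then \eqref{energy} gives $\|U\|_{H^s}\le C\varepsilon$ there, and \eqref{Fest} gives $Y(t)\le C\varepsilon(1+t)^{-2}$. For small $\varepsilon_0$ this improves the assumption. A continuity argument and \eqref{energy} finish the proof.
\end{proof}

\section{The dissipation along lattice lines}\label{sec:low}

This section proves \eqref{introlow}. No smallness of the data is used.

\begin{proposition}\label{low}
There is $C_*$ such that the following holds for large $\La$. Let $M\ge1$ and $T\le\La^{1/8}$. If a smooth solution satisfies \eqref{norm}, $\|U_0\|_{H^N}\le M$ and $\sup_{[0,T]}\|U\|_{H^N}\le\La^{1/10}$, then
\[
\|U(t)\|_{H^s}\le C_*M^{2s+3}(1+t)^{-2},\qquad0\le t\le T .
\]
\end{proposition}

\begin{proof}
Choose one primitive vector $p$ on each line through the origin that contains nonzero lattice points. Set
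\[
U^p=\sum_{k\in\Z p\setminus\{0\}}\widehat U(k)e^{ik\cdot x},\qquad y_\ell=\||D|^\ell U^p\|^2,\qquad\varepsilon_p=\La^{-1/2}|p|^{-3\tau}.
\]
Call a function of time \emph{negligible} if it equals $g_1'+g_2$ with $|g_1|+|g_2|\le C\varepsilon_p$. With $\cH=\La^{1/10}$, the hypothesis and \eqref{Fest} give
\begin{equation}\label{zbound}
|z_{k,\omega}|\le\cH|k|^{-N},\qquad|f_{k,\omega}|\le C\cH^3|k|^{2-N}.
\end{equation}
For $\ell\in\{0,s\}$, the skew-symmetry of $\cL$ yields
\begin{equation}\label{line}
\frac12y_\ell'+\sum_{k\in\Z p\setminus\{0\}}|k|^{2\ell+2}\,\K\widehat U(k)\cdot\overline{\widehat U(k)}
=\big\langle Q(U,U)+F_1,\,|D|^{2\ell}U^p\big\rangle .
\end{equation}

\emph{Step 1: the oscillating terms.} Let $Z$ be a product of two or three factors $z$ or $\bar z$. By \eqref{zeq}, $Z'=-i\La\Phi Z+\widetilde Z$, where $\Phi$ is the signed sum of the eigenvalues and $\widetilde Z$ is the sum of the products with one $z$ replaced by $f$. If $\Phi\ne0$, then
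\begin{equation}\label{ibp}
Z=(i\La\Phi)^{-1}(\widetilde Z-Z').
\end{equation}

Expand the dissipation in \eqref{line} in the eigenvectors. Since $|n\times\hat k|$ is constant on the line, Lemma \ref{two}(2) shows that the diagonal part is at least $\nu_py_{\ell+1}$, where $\nu_p=c|p|^{-\tau}\le1$. To the off-diagonal part we apply \eqref{ibp} and Lemma \ref{two}(1). By \eqref{zbound}, the resulting terms are at most
\[
C\La^{-1}\cH^4\sum_{k\in\Z p\setminus\{0\}}|k|^{2s+2+\tau}|k|^{4-2N}\le C\varepsilon_p ,
\]
so the off-diagonal part is negligible. The term with $F_1$, and the terms of $Q(U,U)$ that contain $\widehat U(0)$, are $O(\varepsilon_p)$ by \eqref{Fest} and \eqref{mean}.

Consider next the interactions $l+l'=k\in\Z p\setminus\{0\}$ with $l\notin\Z p$. Their coefficients are $O(|l|+|l'|)$. Apply Lemma \ref{three} to $(l,l',-k)$, noting that $H(-k)=-H(k)$. The exceptional triples contribute nothing, by Lemma \ref{null}(1). For the others, \eqref{ibp} and \eqref{threewave} produce terms bounded by
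\[
C\La^{-1}\cH^5\sum_{k\in\Z p\setminus\{0\}}|k|^{2s+2-N}\sum_{l+l'=k}(|l||l'|)^{\tau+3-N}\le C\varepsilon_p .
\]
Here we used $\La^{-1}\cH^5=\La^{-1/2}$ and \eqref{exps}. We conclude that
\begin{equation}\label{line2}
\tfrac12y_\ell'+\nu_py_{\ell+1}\le\big\langle Q(U^p,U^p),|D|^{2\ell}U^p\big\rangle+\text{negligible}.
\end{equation}

\emph{Step 2: the $L^2$ norm.} We have $\partial_tU^p=-\La\cL U^p+f^p$, where $f^p$ has the coefficients $f_{k,\omega}$ with $k\in\Z p\setminus\{0\}$. Lemma \ref{null}(2) gives
\[
\langle Q(U^p,U^p),U^p\rangle=\La^{-1}\Big(\int\nabla\eta_3(U^p)\cdot f^p-\frac d{dt}\int\eta_3(U^p)\Big),
\]
which is negligible by \eqref{zbound}. So $y_0'+2\nu_py_0\le g_1'+g_2$ with $|g_1|+|g_2|\le C\varepsilon_p$. Applying Gr\"onwall's inequality to $y_0-g_1$, we find
\begin{equation}\label{y0}
y_0(t)\le y_0(0)e^{-2\nu_pt}+C\varepsilon_p/\nu_p .
\end{equation}
Since $y_0(0)\le M^2|p|^{-2N}$ and $\varepsilon_p\le C\nu_p^3$, it follows that $y_0/\nu_p^2\le CM^2$, uniformly in $p$.

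\emph{Step 3: the $H^s$ norm.} The spectrum of $U^p$ lies on a line, so the one-dimensional inequality $\sum_k|\widehat{U^p}(k)|\le Cy_0^{1/4}y_1^{1/4}$ holds. If $l+l'=k$, then $|k|^{2s}(|l|+|l'|)\le C|k|^s(|l|^{s+1}+|l'|^{s+1})$. Young's convolution inequality and interpolation now give, with $\delta=1/(4s+4)$,
\begin{align*}
\big|\langle Q(U^p,U^p),|D|^{2s}U^p\rangle\big|
&\le Cy_0^{1/4}y_1^{1/4}y_s^{1/2}y_{s+1}^{1/2}\le Cy_0^{1/2+\delta}y_{s+1}^{1-\delta}\\
&\le\tfrac12\nu_py_{s+1}+C\nu_p(y_0/\nu_p^2)^{2s+2}y_0 .
\end{align*}
Thus $y_s'+\nu_py_s\le CM^{4s+4}\nu_py_0+\text{negligible}$. Using \eqref{y0}, we obtain
\[
y_s(t)\le CM^{4s+4}\big(y_s(0)e^{-\nu_pt}+\varepsilon_p/\nu_p\big).
\]

Finally we sum over $p$. We have $y_s(0)\le|p|^{-2(N-s)}y_N(0)$ and $N-s\ge2\tau$. Also $|p|^{-4\tau}e^{-\nu_pt}\le C(1+t)^{-4}$ and $\sum_p\varepsilon_p/\nu_p\le C\La^{-1/2}$. Adding the mean \eqref{mean}, we get
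\[
\|U(t)\|_{H^s}^2\le CM^{4s+6}\big((1+t)^{-4}+\La^{-1/2}\big).
\]
For $t\le\La^{1/8}$ the second term is at most a constant times the first.
\end{proof}

\section{High-order energy estimates}\label{sec:high}

This section replaces the exponential bound that \eqref{energy} would give by a polynomial one.

\begin{proposition}\label{high}
There are an absolute constant $C_0\ge2$ and a number $\mu_0$, independent of $\La$, with the following property. Let $\mu\ge\mu_0$, $\La\ge\mu^{C_0}$ and $T\le\mu$. If a smooth solution satisfies $\|U_0\|_{H^N}\le\mu$ and $\sup_{[0,T]}\|U\|_{H^s}\le\mu$, then
\[
\sup_{[0,T]}\|U\|_{H^N}\le\mu^{C_0}.
\]
\end{proposition}

We assume these hypotheses throughout the section. The symbol $\pw$ denotes a power of $\mu$ with an absolute exponent. Multiplicative constants are absorbed into it by increasing $\mu_0$. Until the last step we use only $\La\ge\mu^2$, so these exponents do not depend on $C_0$. Set
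\[
W=(\sqrt\Theta\,|D|^Na,\ |D|^Nu),\qquad V=|D|^N(\theta,b),
\]
\[
X=1+\||D|^NU\|+\|\nabla V\|,\qquad\cZ=1+\|U\|_{H^{N-1}}+\|V\| .
\]
The quantity $\cZ$ is of lower order than $X$. Note that $\|W\|_{H^{-1}}\le\pw\cZ$ and $\cZ\le\pw X$.

Write $W=(W_0,W')$, where $W'$ is the velocity part. The acoustic operator $\mathcal AW=(\dv W',\nabla W_0)$ has symbol $i|k|(\Pi_1-\Pi_{-1})$. Here $\Pi_{\pm1}(k)$ is the orthogonal projection onto $(1,\pm\hat k)$, and $\Pi_0(k)$ is the one onto $\{(0,v):k\cdot v=0\}$. Put $W^j=\Pi_j(D)W$. All homogeneous symbols are set to zero at $k=0$.

The coupling to the diffusive variables is the operator
\[
\cM W=(\lambda\dv W',\ n\dv W'-n\cdot\nabla W').
\]
Its symbol satisfies $|\cM(k)\Pi_jw|=|k|d_j(k)|\Pi_jw|$, where
\[
d_0(k)=|n\cdot\hat k|,\qquad d_{\pm1}(k)=\big(\tfrac12(\lambda^2+|n\times\hat k|^2)\big)^{1/2}.
\]
The part of $W$ that is damped is measured by
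\[
\cY^2=\sum_j\|d_j(D)W^j\|^2=\sum_j\||D|^{-1}\cM W^j\|^2 .
\]

We use two elementary facts. First, let $q$ be homogeneous of degree zero and Lipschitz on the sphere, with norm $\|q\|_*$. Then
\begin{equation}\label{lip}
|q(k+l)-q(k)|\le C\|q\|_*\,|l|/\max(|k|,|k+l|).
\end{equation}
By Young's convolution inequality, the operators $[q(D),\varphi]\nabla$ and $[q(D),\varphi]|D|$ therefore have $L^2$ norm at most $C\|q\|_*\|\varphi\|_{H^3}$. Similarly $[|D|,\varphi]$ has norm at most $C\|\varphi\|_{H^3}$.

Second, $|D|^N=(-\Delta)^{N/2}$ is a differential operator. The Leibniz rule and the Gagliardo--Nirenberg inequality give
\begin{equation}\label{leib}
|D|^N(A_j\partial_jU)=A_j\partial_j|D|^NU+\big(B_j'(U/\La)|D|^NU\big)\partial_jU-N\sum_i\partial_iA_j\,\partial_i\partial_j|D|^{N-2}U+r_j,
\end{equation}
with $\|r_j\|\le\pw\cZ$. Indeed, every product in $r_j$ has at most $N-1$ derivatives on each factor, and either has total order $N+1$ with at least two derivatives on each of two factors, or has at least three differentiated factors.

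\begin{lemma}\label{eqs}
For $j\in\{0,\pm1\}$,
\begin{align}
\partial_tW^j+u\cdot\nabla W^j+ij\La\sqrt\Theta\,|D|W^j&=\La\Pi_j\cM^*V+g^j,&\|g^j\|&\le\pw X,\label{Weq}\\
\partial_tV&=-\La\cM W+g,&\|g\|_{H^{-1}}&\le\pw X.\label{Veq}
\end{align}
\end{lemma}

\begin{proof}
Apply $|D|^N$ to the first two equations of \eqref{sys}, use \eqref{leib}, and multiply the first by $\sqrt\Theta$. The functions $D_t\Theta$, $\La\nabla\Theta$ and $\rho^{-1}h-\La n$ are bounded by $\pw$. Hence
\[
\partial_tW+u\cdot\nabla W+\La\sqrt\Theta\,\mathcal AW=\La\cM^*V+O_{L^2}(\pw X).
\]
Now apply $\Pi_j(D)$. The commutators with $u$ and with $\La(\sqrt\Theta-1)$ are controlled by \eqref{lip}, which gives \eqref{Weq}. Equation \eqref{Veq} follows from the last two components of \eqref{lin}, because the corresponding components of $\K\Delta U+F$ are bounded in $H^{N-1}$ by $\pw X$.
\end{proof}

\begin{lemma}\label{top}
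The energy $\cE=\int G|D|^NU\cdot|D|^NU$ satisfies
\begin{equation}\label{topeq}
\cE'+c\|\nabla V\|^2\le\operatorname{Re}\sum_{l\ne0}\sum_\omega z_{l,\omega}\big\langle e^{il\cdot x}m_{l,\omega}(D)W,W\big\rangle+\pw X\Big(\cZ+\frac X\La\Big).
\end{equation}
The $4\times4$ symbols $m_{l,\omega}(k)$ are polynomials in $\hat k$, independent of $t$ and $\La$, with $\|m_{l,\omega}\|_*\le C|l|$. Moreover $\Pi_0(k')m_{l,0}(k)\Pi_0(k)=0$ for all $k,k'$.
\end{lemma}

\begin{proof}
Apply $|D|^N$ to \eqref{sys} and pair with $2G|D|^NU$. The right side of \eqref{sys} contributes at most $-c\|\nabla V\|^2+\pw X^2/\La$. The time derivative and the first term of \eqref{leib} leave
\[
\int\Big(\partial_tG+\sum_j\partial_j(GA_j)\Big)|D|^NU\cdot|D|^NU .
\]
This term and the two middle terms of \eqref{leib} are quadratic in $|D|^NU$, and one factor may carry a multiplier $\hat k_i\hat k_j$. Up to $O(\pw/\La)$, their coefficients are constant linear combinations of first derivatives of $U$. For $\partial_tG$ this follows from \eqref{lin}.

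The terms containing $V$, and those containing $r_j$, are at most $\pw X\cZ$. In the others we replace $|D|^N(a,u)$ by $W$, at a cost $\pw X^2/\La$, and discard the mean of $W$, at a cost $\pw X\cZ$. Expanding $\nabla U$ in the waves $e_{l,\omega}e^{il\cdot x}$ gives \eqref{topeq}.

It remains to examine the terms in which both top-order factors are $|D|^Nu$. The velocity block of $\partial_tG+\sum\partial_j(GA_j)$ is $\partial_t\rho+\dv(\rho u)=0$. In \eqref{leib}, such terms come only from $u\cdot\nabla u$, so their coefficient is a derivative of $u$. An entropy wave has no velocity, and the last assertion follows.
\end{proof}

The next lemma is the key step. For $l\in\Z^3$ and a matrix symbol $q$, let
\[
I_q^{jj'}=\big\langle e^{il\cdot x}q(D)W^j,W^{j'}\big\rangle=\sum_kq(k)\widehat{W^j}(k)\cdot\overline{\widehat{W^{j'}}(k+l)} .
\]

\begin{lemma}\label{avg}
Let $m$ be homogeneous of degree zero and Lipschitz on the sphere. Let $z'=-i\La\omega z+f$ with $|\omega|\le C|l|$. Assume either that $j\ne j'$, or that $j=j'$, $l\ne0$, $\omega$ is an eigenvalue of $H(l)$ and $(j,\omega)\ne(0,0)$. Then $zI_m^{jj'}=\cC'+\mathcal R$, where
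\[
|\cC|\le\Gamma\La^{-1}\cE,\qquad|\mathcal R|\le\Gamma X\Big(\cY+\cZ+\frac X\La\Big),\qquad
\Gamma=\pw(1+|l|)^{\tau+2}\|m\|_*(|z|+|f|).
\]
If $j\ne j'$, the term $\cY$ can be omitted.
\end{lemma}

\begin{proof}
Put $w=\La(\sqrt\Theta-1)$, $\mathcal T_j=u\cdot\nabla+ijw|D|$ and $\mathcal O=e^{il\cdot x}q(D)$. By \eqref{Weq},
\begin{equation}\label{Ider}
\frac d{dt}I_q^{jj'}=i\La I^{jj'}_{(j'|k+l|-j|k|)q}+\La J_1+J_2,
\end{equation}
where
\begin{align*}
J_1&=\langle\mathcal O\Pi_j\cM^*V,W^{j'}\rangle+\langle\mathcal OW^j,\Pi_{j'}\cM^*V\rangle,\\
J_2&=\langle\mathcal O(g^j-\mathcal T_jW^j),W^{j'}\rangle+\langle\mathcal OW^j,g^{j'}-\mathcal T_{j'}W^{j'}\rangle .
\end{align*}

\emph{Case $j\ne j'$.} Take $q=m/(i(j'-j)|k|)$. This symbol has degree $-1$, so $\mathcal O$ absorbs the derivative in $\mathcal T_j$ and in $\cM^*$. With $L=(1+|l|)\|m\|_*$, we get
\[
|J_1|\le CL\|V\|\|W\|,\qquad|J_2|\le\pw LX^2 .
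\]
Furthermore, $i(j'|k+l|-j|k|)q=m+O(L/|k|)$ and $|\La^{-1}z'|\le C|l||z|+|f|$. Multipliers of degree $-1$ contribute a factor $\|W\|_{H^{-1}}\|W\|\le\pw\cZ X$. Thus $\cC=\La^{-1}zI_q^{jj'}$ has the required properties, and $\cY$ does not appear.

\emph{Case $j=j'$.} We first estimate $J_1$ and $J_2$ for $q$ of degree zero. The operator $\mathcal T_j+\mathcal T_j^*$ has norm at most $\pw$. Also
\[
[\mathcal T_j,\mathcal O]=[\mathcal T_j,e^{il\cdot x}]q(D)+e^{il\cdot x}\big([u,q(D)]\cdot\nabla+ij[w,q(D)]|D|\big)
\]
has norm at most $\pw|l|\|q\|_*$. So no derivative is lost, and
\begin{equation}\label{J2}
|J_2|\le\pw|l|\|q\|_*X^2 .
\end{equation}
By duality, $|\Pi_j\cM^*(k)|\le|k|d_j(k)$. We use \eqref{lip} to move the weight $d_j$ between the frequencies $k$ and $k+l$, so that it falls on $W^j$. This gives
\begin{equation}\label{J1}
|J_1|\le C\|q\|_*\|\nabla V\|\big(\cY+|l|\|W\|_{H^{-1}}\big).
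\end{equation}

If $j=0$, the first term in \eqref{Ider} vanishes. Take $q=m/(-i\omega)$, so that $\|q\|_*\le C|l|^\tau\|m\|_*$ by Lemma \ref{two}. Then $\cC=\La^{-1}zI_q^{00}$ satisfies
\[
\cC'=zI_m^{00}+\La^{-1}fI_q^{00}+zJ_1+\La^{-1}zJ_2,
\]
and \eqref{J2} and \eqref{J1} give the claim.

If $j=\pm1$ in the conductive case, then $d_j\ge c$. Hence $|I_m^{jj}|\le C\|m\|_*\cY X$, and we take $\cC=0$.

Let $j=\pm1$ in the isentropic case. Choose a smooth partition of unity $\psi_1+\psi_{-1}=1$ on the sphere such that $\psi_\epsilon$ vanishes near $-\epsilon\hat n$. On the support of $\psi_\epsilon$ we have $|\hat k-\epsilon\hat n|\le Cd_j(k)$. Since $0\le|k+l|-|k|-\hat k\cdot l\le|l|^2/(2|k|)$, it follows that
\begin{equation}\label{group}
\big||k+l|-|k|-\epsilon\hat n\cdot l\big|\le C|l|d_j(k)+|l|^2/|k|
\end{equation}
there. Take
\[
q_\epsilon=\frac{\psi_\epsilon m}{i(j\epsilon\,\hat n\cdot l-\omega)} .
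\]
Lemma \ref{two}(1) gives $\|q_\epsilon\|_*\le C|l|^\tau\|m\|_*$. By \eqref{Ider},
\[
\big(\La^{-1}zI^{jj}_{q_\epsilon}\big)'=zI^{jj}_{\psi_\epsilon m}+ijzI^{jj}_{(|k+l|-|k|-\epsilon\hat n\cdot l)q_\epsilon}+\La^{-1}fI^{jj}_{q_\epsilon}+zJ_1+\La^{-1}zJ_2 .
\]
By \eqref{group}, the second term on the right is at most $C|z||l|^2\|q_\epsilon\|_*(\cY+\|W\|_{H^{-1}})\|W\|$. The last three terms are bounded as before. Summing over $\epsilon=\pm1$ completes the proof.
\end{proof}

The remaining error $\cY$ is controlled by the hidden damping.

\begin{lemma}\label{damp}
There is a real function $\cC_2$ with $|\cC_2|\le\pw\La^{-1}\cE$ and
\[
\cC_2'+\cY^2\le\pw X\Big(\cZ+\frac X\La\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{Veq},
\[
\frac d{dt}\La^{-1}\big\langle V,|D|^{-2}\cM W\big\rangle+\||D|^{-1}\cM W\|^2
=\La^{-1}\big\langle g,|D|^{-2}\cM W\big\rangle+\La^{-1}\big\langle V,|D|^{-2}\cM\partial_tW\big\rangle .
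\]
The first term on the right is at most $\pw X^2/\La$. By \eqref{Weq}, $\||D|^{-2}\cM\partial_tW\|\le\pw\La X$, so the second is at most $\pw\cZ X$. Finally,
\[
\||D|^{-1}\cM W\|^2=\cY^2+\sum_{j\ne j'}\big\langle|D|^{-2}\cM^*\cM W^j,W^{j'}\big\rangle .
\]
We apply Lemma \ref{avg} to the cross terms, with $l=0$, $\omega=0$ and $z=1$, and take real parts.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Decompose both factors $W$ in \eqref{topeq} into the $W^j$. The terms with $j=j'=0$ and $\omega=0$ vanish by Lemma \ref{top}. Lemma \ref{avg} applies to all the others. Since $s\ge\tau+7$, \eqref{zeq} and \eqref{Fest} give
\[
\sum_{l,\omega}|l|^{\tau+3}\big(|z_{l,\omega}|+|f_{l,\omega}|\big)\le\pw ,
\]
so the corrections and the errors can be summed. We obtain a real function $\cC_1$ with $|\cC_1|\le\pw\La^{-1}\cE$, and an absolute constant $C_1$, such that
\begin{align*}
(\cE-\cC_1)'+c\|\nabla V\|^2&\le\mu^{C_1}X\cY+\mu^{C_1}X(\cZ+X/\La),\\
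\cC_2'+\cY^2&\le\mu^{C_1}X(\cZ+X/\La).
\end{align*}
Set $\widetilde\cE=\cE-\cC_1+\mu^{2C_1+2}\cC_2$. Since $\mu^{C_1}X\cY\le\mu^{2C_1+2}\cY^2+\mu^{-2}X^2$,
\[
\widetilde\cE'+c\|\nabla V\|^2\le\mu^{-2}X^2+\mu^{3C_1+3}X(\cZ+X/\La).
\]
Interpolation with $\|U\|\le\mu$ gives $\cZ\le\delta X+C\delta^{-N}\mu$ for $0<\delta<1$. Choose $\delta=\mu^{-3C_1-5}$. If $C_0$ is large, the condition $\La\ge\mu^{C_0}$ ensures that $\frac12\cE\le\widetilde\cE\le2\cE$ and $\La^{-1}\le\delta$. Then
\[
\widetilde\cE'+c\|\nabla V\|^2\le C\mu^{-2}X^2+\pw\le C\mu^{-2}\big(\widetilde\cE+\|\nabla V\|^2\big)+\pw .
\]
For $\mu\ge\mu_0$ the term with $\nabla V$ is absorbed by the left side. Since $T\le\mu$ and $\cE(0)\le C\mu^2$, Gr\"onwall's inequality gives $\cE\le\pw$ on $[0,T]$. Increasing $C_0$ if necessary, we obtain the proposition.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

This section combines Propositions \ref{small}, \ref{low} and \ref{high}.

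\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be given by \eqref{exps}. Increase $C_*$ so that $C_*\ge\max(1,\mu_0,\varepsilon_0^{-1})$, and set
\[
\mu=C_*M^{2s+3},\qquad\beta=C_0(2s+3),\qquad\alpha=\frac1{20\beta}.
\]
If $M\le\La^\alpha$ and $\La_0$ is large, then
\begin{equation}\label{choice}
\mu^{C_0}\le C_*^{C_0}\La^{1/20}\le\tfrac12\La^{1/10}.
\end{equation}
In particular $M\le\mu\le\La^{1/8}$ and $\mu^{C_0}\le\La$.

Let $T\le\mu$, and suppose that the solution exists on $[0,T]$ with $\|U\|_{H^N}\le\La^{1/10}$. For large $\La_0$, this keeps $\|U\|_{L^\infty}$ below $\frac12c_*\La$. Proposition \ref{low} gives
\begin{equation}\label{final}
\|U(t)\|_{H^s}\le\mu(1+t)^{-2},\qquad0\le t\le T .
\end{equation}
Proposition \ref{high} and \eqref{choice} then give $\|U\|_{H^N}\le\mu^{C_0}\le\frac12\La^{1/10}$ on $[0,T]$. By continuity and the continuation criterion, the solution exists on $[0,\mu]$ and satisfies both bounds there.

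At time $\mu$, \eqref{final} gives $\|U(\mu)\|_{H^s}\le\mu^{-1}\le\varepsilon_0$. By Proposition \ref{small}, the solution is global. For $t\ge\mu$ it satisfies $\|U(t)\|_{H^N}\le C\mu^{C_0}$ and
\[
\|U(t)\|_{H^4}\le C\mu(1+\mu)^{-2}(1+t-\mu)^{-2}\le C\mu(1+t)^{-2}.
\]
Since $\mu\le\mu^{C_0}\le CM^\beta$, the theorem follows.
\end{proof}

\end{document}
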